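\documentclass{amsart}
\numberwithin{equation}{section}
\usepackage{amsmath, amssymb, amsthm}

\newcommand{\Real}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\gder}{\fg^{\mathrm{der}}}
\newcommand{\Jder}{J^{\mathrm{der}}}
\newcommand{\weyl}{\mathcal{W}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Hk}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\zz}{\mathcal{Z}}
\newcommand{\MM}{\mathsf{M}}
\newcommand{\Ls}{\Lambda^{s}}
\newcommand{\Tb}{\overline{\Theta}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
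\newcommand{\im}{\operatorname{im}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\AV}{\operatorname{AV}}
\newcommand{\AS}{\operatorname{AS}}
\newcommand{\ann}{\operatorname{Ann}}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\begin{document}

\title[Capelli identities and the image of theta lifting]
{Capelli identities and the image of the theta correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Theta lifts satisfy a system of noncommutative Capelli identities. We prove
a converse. For every irreducible real reductive dual pair, in any range,
the big theta functor is an equivalence between the $(\fg',K')$-modules of
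one member and those modules of the other member that satisfy the
identities, once the modules whose associated varieties miss two explicit
open sets are discarded. This classifies a large family of irreducible
admissible representations in terms of smaller groups. We then show that
unitarity forces the identities to hold, under a condition on the nilpotent
orbit. As an application, every irreducible unitary representation of a
real symplectic or metaplectic group whose orbit has a Jordan block of size
one is a distinguished constituent of a big theta lift from an orthogonal
group. Analogous results hold for all real classical groups.
\end{abstract}
\keywords{Reductive dual pair, theta correspondence, Capelli identity,
rank ideal, associated variety, unitary representation}
\subjclass[2020]{Primary 22E46; Secondary 17B35, 11F27}

\maketitle

\section{Introduction and the main results}

A sufficiently small representation of a real classical group is expected
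to come from a smaller classical group by way of the oscillator
representation. The basic result in this direction goes back to Howe and
Li: an irreducible unitary representation of low rank is, up to a
character, the theta lift of a unitary representation for a dual pair in
the stable range, \cite{Howe_Rank, Li}. The proof uses Mackey theory for a
parabolic subgroup, and it needs both unitarity and the stable range. On
the algebraic side, Protsak \cite{Protsak} bounded the annihilator of a
theta lift from below by means of the transfer of ideals, and read the
bound as a system of \emph{noncommutative Capelli identities}. The simplest
of these identities form the rank ideal, and they hold on all theta lifts
from a group of a given size.

The purpose of this paper is to prove a converse. We show that a
representation satisfying these identities does come from the smaller
group, provided that its nilpotent orbit has Jordan blocks of size one of
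the right kind. Neither unitarity nor the stable range is required, and the
conclusion is an equivalence of categories. We then show that, under a
similar condition on the orbit, a unitary representation satisfies the
identities automatically.

Let $(G_0,G_0')$ be an irreducible reductive dual pair in a real symplectic
group, and let $(G,G')\subset Sp(W)$ be its complexification. Write
$\fg=\fk\oplus\fp$ and $\fg'=\fk'\oplus\fp'$ for the Cartan decompositions,
$K$ and $K'$ for the complexified maximal compact subgroups, and $K^\circ$
for the identity component of $K$. All modules are understood to be genuine
for the metaplectic covers, see Section \ref{subsec:fock}. The Weyl algebra
$\weyl$ of $W$ receives homomorphisms $R:U(\fg)\to\weyl$ and
$L:U(\fg')\to\weyl$, and
\[
J=\ker R
\]
is the \emph{rank ideal}. Let $\F$ be the Fock model of the oscillator
representation. For a $(\fg',K')$-module $N$, put
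\[
\Theta(N)=(\F\otimes N)_{\fg',K'}.
\]
This is a $(\fg,K)$-module annihilated by $J$. If $N$ is the contragredient
of an irreducible module $\rho'$, then $\Theta(N)$ is the big theta lift of
$\rho'$. When nonzero, it has a unique irreducible quotient, the Howe lift
of $\rho'$, \cite{Howe_Transcending}.

In Section \ref{subsec:stable} we define an open subset $Y'$ of $\fp'^*$
and a subset $Y$ of $\fp^*$ that is open in the zero set of $\gr J$. Their
nilpotent points are easy to describe. A nilpotent $y\in\fp^*$ lies in $Y$
if and only if its signed Young diagram has the following two properties.
\begin{enumerate}
\item Deleting the first column leaves a signed Young diagram for $G_0'$.
\item There is a row of length one. If $G_0$ is $O(p,q)$, $U(p,q)$ or
$Sp(p,q)$, there is such a row of each sign.
\end{enumerate}
The nilpotent orbits in $Y'$ are the results of these deletions. Condition
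(1) does not restrict $y$. It selects the dual pair, which we call the
\emph{descent} of $y$.

\begin{definition}
Let $\C'$ be the category of finitely generated $(\fg',K')$-modules, and
let $\C$ be the category of finitely generated $(\fg,K^\circ)$-modules
annihilated by $J$. A module is \emph{negligible} if its associated variety
does not meet $Y'$, respectively $Y$. The negligible modules form Serre
subcategories $\N'\subset\C'$ and $\N\subset\C$.
\end{definition}

\begin{theorem}\label{thm:equivalence}
For every irreducible real reductive dual pair, the functor $\Theta$
induces an equivalence of abelian categories $\C'/\N'\to\C/\N$.
\end{theorem}

In the strict stable range, for instance for $(O(p,q),Sp(2k,\Real))$ with
$p,q>2k$, we have $Y'=\fp'^*$ and $\N'=0$. In that case the whole category
$\C'$ is recovered from the larger group. In every range the theorem gives
a classification of irreducible modules.

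\begin{theorem}\label{thm:eta}
Let $N$ run over the irreducible $(\fg',K')$-modules that are not
negligible.
\begin{enumerate}
\item[(A)] The module $\Theta(N)$ has exactly one composition factor
$\eta(N)$ that is not negligible, and it occurs with multiplicity one.
\item[(B)] Every irreducible $(\fg,K)$-module that is annihilated by $J$
and is not negligible is isomorphic to $\eta(N)\otimes\chi$, for a unique
$N$ and a unique character $\chi$ of $K/K^\circ$.
\item[(C)] The part of the associated cycle of $\eta(N)$ lying in $Y$ is
obtained from the part of the associated cycle of $N$ lying in $Y'$ by
adding a first column to each diagram and keeping the multiplicities.
\end{enumerate}
\end{theorem}

Our third theorem makes no assumption about the annihilator. The rows of
length one in the diagram of a nilpotent $y\in\fp^*$ define a real
classical Lie algebra $\fg_0(y)$, of the same family as the Lie algebra of
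$G_0$. It is a direct factor of the reductive centralizer of the real
nilpotent element attached to $y$ by the Kostant--Sekiguchi correspondence.

\begin{theorem}\label{thm:unitary}
Let $G_0$ be a real classical group. Let $\rho$ be an irreducible unitary
representation of $G_0$ or, if $G_0=Sp(2n,\Real)$, of its metaplectic
cover. Suppose that $y$ lies in an open $K$-orbit of the associated variety
of $\rho$, and that the derived algebra of $\fg_0(y)$ is nonzero and has no
compact simple factor. Let $(G_0,G_0')$ be the descent of $y$. Then the
Harish-Chandra module of $\rho$, tensored with a suitable one-dimensional
module, is annihilated by $J$ and is isomorphic to $\eta(N)$ for some
irreducible $N$.
\end{theorem}

For the symplectic and metaplectic groups, the hypothesis just says that
the first column of the diagram is longer than the second. Low rank, by
comparison, means that the first column contains more than half of all the
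boxes. The orbit $(2n-2,1,1)$, for example, is covered by Theorem
\ref{thm:unitary}, although its descent involves $O(n-1,n-2)$. For $O(p,q)$
the hypothesis asks for at least three rows of length one, not all of the
same sign. In the low rank range Li's theorem gives more than ours, namely
that $N$ is unitary and that $\eta(N)$ is the Howe lift. We do not prove
these two properties in general. The second is discussed in Section
\ref{sec:duality}.

Associated cycles of theta lifts were computed in the stable range by
Nishiyama--Zhu and Loke--Ma, \cite{NZ, LM}. Barbasch, Ma, Sun and Zhu went
beyond that range for special unipotent representations, and showed by a
counting argument that their construction exhausts them, \cite{BMSZ}.
Proposition \ref{prop:exact} below follows the method of these papers. The
new ingredient in Theorem \ref{thm:equivalence} is Proposition
\ref{prop:universal}, which recovers the universal modules for $U(\fg)/J$
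from the Fock model. It uses the subleading terms of the Capelli
identities, in the manner of Vogan's proof that isotropy representations
are admissible, \cite{Vogan}. Theorem \ref{thm:unitary} rests on a
criterion for an ideal to annihilate a unitary representation, Theorem
\ref{thm:criterion}, valid for all semisimple groups. Its proof combines
the character expansion of Barbasch and Vogan \cite{BV} with an argument in
the style of Mautner's lemma. The letter $\eta$ is borrowed from the work
of Gurevich and Howe on finite classical groups, \cite{GH}.

\section{Preliminaries}

We fix conventions and collect the geometric facts about moment maps that
will be needed. The structure theory of dual pairs is taken from
\cite{Howe_Remarks, Howe_Transcending}. We allow $G_0'$ to be trivial.

\subsection{The Fock model and filtrations}\label{subsec:fock}

Choose a compatible complex structure $\mathrm{j}$ on the real symplectic
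space that induces the Cartan involutions $\vartheta$ of $G_0$ and $G_0'$.
Then $\varsigma=\sqrt{-1}\,\mathrm{j}$ is an involution of $W$, and its
fixed space $\Lambda$ is a $K\times K'$-stable lagrangian. We identify
$\gr\weyl$ with $\CC[W]$ and choose the sign of $\sqrt{-1}$ so that the
degree filtration of the Fock model has $\gr\F=\CC[\Lambda]$.

The group $K\times K'$ acts on $\F$ by linear substitutions. For $x\in\fk$,
the operator $R(x)$ is the derivative of this action plus a scalar
$\delta(x)$. A character $\delta'$ of $\fk'$ is defined in the same way.
By a $(\fg,K)$-module we mean a $\fg$-module with a compatible algebraic
action of $K$ that has \emph{twist} $\delta$: each $x\in\fk$ acts as the
derivative of the $K$-action plus $\delta(x)$. These are the same thing as
genuine modules for the metaplectic cover. The same convention applies to
$K^\circ$, and $(\fg',K')$-modules are given the twist $-\delta'$.

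The $(\fg',K')$-modules are the nondegenerate left modules over a Hecke
algebra $\Hk$, \cite[Chapter I]{KV}. Through the antipode, $\F$ is a right
$\Hk$-module, and $\Theta(N)=\F\otimes_{\Hk}N$. For a finite-dimensional
$K'$-module $\sigma$, the module $P(\sigma)=U(\fg')\otimes_{U(\fk')}\sigma$
is projective, and $\Theta(P(\sigma))=(\F\otimes\sigma)^{K'}$. A finitely
generated projective right module $P$ has a dual left module $P^\vee$, with
\begin{equation}\label{eq:dual}
\Hom_{\Hk}(P,X)=X\otimes_{\Hk}P^\vee,\qquad
\Hom_{\Hk}(P^\vee,N)=P\otimes_{\Hk}N.
\end{equation}

We write $U_d$ for the standard filtration of $U(\fg)$. When comparing with
$\F$, the elements of $\fg$ and $\fg'$ are counted with degree two. Good
filtrations on modules are taken to be stable under $K^\circ$ or $K'$. The
associated graded module is then a coherent sheaf on $\fp^*$ or $\fp'^*$,
and its support is the associated variety $\AV$.

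\begin{lemma}\label{lem:spectral}
Let $C$ be a complex of finitely generated modules over an enveloping
algebra, with good filtrations respected by the differential. Then
$\gr H_i(C)$ is a subquotient of $H_i(\gr C)$. The two coincide near any
point outside the supports of $H_{i-1}(\gr C)$ and $H_{i+1}(\gr C)$.
\end{lemma}
\begin{proof}
The spectral sequence of the filtered complex consists of finitely
generated modules over the symmetric algebra and linear differentials. By
the Artin--Rees lemma, it stabilizes in each homological degree.
\end{proof}

\subsection{Moment maps}

The pair $(G,G')$ is an irreducible complex dual pair or, when $G_0$ is a
complex group, a product of two such pairs. In the latter case, what
follows applies to each factor. Let $V$ and $V'$ be the defining modules.
If $\fg$ is orthogonal or symplectic, then $W=\Hom(V',V)$, and the moment
maps $r:W\to\fg^*$ and $l:W\to\fg'^*$ are, up to sign, $r(w)=ww^*$ and
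$l(w)=w^*w$. If $\fg$ is general linear, then $W$ consists of pairs of maps
$a:V'\to V$, $b:V\to V'$, and the moment maps are $ab$ and $ba$. Both
moment maps intertwine $\varsigma$ with $-\vartheta$. Hence they send
$\Lambda$ into $\fp^*$ and $\fp'^*$.

By the First Fundamental Theorem, $r$ identifies $W/\!/G'$ with a closed
subvariety $\D\subseteq\fg^*$, and $R$ maps $U_d$ onto the $G'$-invariants
of degree at most $2d$ in $\weyl$. Therefore $\gr J$ is the ideal of $\D$.
Let $\D^\circ\subseteq\D$ be the open set of matrices of rank $\dim V'$.
Put $W^\circ=r^{-1}(\D^\circ)$ and $\Lambda^\circ=\Lambda\cap W^\circ$.

\begin{lemma}\label{lem:moment}
\begin{enumerate}
\item[(a)] The variety $\D^\circ$ is smooth. Its conormal space at $r(w)$
is the stabilizer $\fg_w$ of $w$ in $\fg$.
\item[(b)] The scheme $\D^\circ\cap\fp^*$ is smooth, $r(\Lambda^\circ)$ is
open in it, and $\Lambda^\circ\to r(\Lambda^\circ)$ is a principal
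$K'$-bundle.
\item[(c)] The map $l:\Lambda^\circ\to\fp'^*$ is smooth.
\end{enumerate}
\end{lemma}
\begin{proof}
The group $G'$ acts freely on $W^\circ$, which is a union of fibers of the
quotient map. So $W^\circ\to\D^\circ$ is a principal $G'$-bundle. For any
moment map, the annihilator of the image of $dr_w$ is $\fg_w$. This proves
(a).

The scheme $\D^\circ\cap\fp^*$ is the fixed locus of the involution
$-\vartheta$ on a smooth variety, so it is smooth. For $w\in\Lambda^\circ$,
the surjection $dr_w$ remains surjective on the fixed subspaces of the
involutions. Hence $\Lambda^\circ\to\D^\circ\cap\fp^*$ is smooth. If $w$
and $gw$ both lie in $\Lambda^\circ$, with $g\in G'$, then
$\vartheta(g)w=gw$, and so $g\in K'$. This proves (b). Finally, $dl_w$ is
surjective because $\fg'_w=0$. Passing to fixed subspaces gives (c).
\end{proof}

\subsection{The stable locus}\label{subsec:stable}

We recall the explicit form of $l|_\Lambda$, see \cite[\S3]{Howe_Transcending}
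and \cite{LM}. The group $K$ is a product of one or two groups of the form
$O(U)$, $Sp(U)$ or $GL(U)$. There are two factors exactly when $G_0$ is
$O(p,q)$, $U(p,q)$ or $Sp(p,q)$. The spaces $\Lambda$ and $\fp'^*$ split
into summands accordingly.
\begin{itemize}
\item For $O(U)$ or $Sp(U)$, the summand of $\Lambda$ is $\Hom(C,U)$ for
some vector space $C$. The summand of $\fp'^*$ is the space of symmetric,
respectively skew, forms $\beta$ on $C$, and $l(w)$ is the pull-back of the
form on $U$. We put
\[
u(\beta)=\dim U-\dim C-\dim\operatorname{rad}\beta.
\]
\item For $GL(U)$, the summand of $\Lambda$ consists of pairs $a:C\to U$,
$b:U\to D$. The summand of $\fp'^*$ is $\Hom(C,D)$, and $l(a,b)=ba$. We put
\[
u(\beta)=\dim U-\dim C-\dim D+\rk\beta.
\]
\end{itemize}
The set $\Lambda^\circ$ is given by the conditions that $w$ and $a$ be
injective and $b$ be surjective. The map $l$ generates $\CC[\Lambda]^K$.
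The same description holds with the two members exchanged. In particular,
$r$ generates $\CC[\Lambda]^{K'}$, and an element $y\in\fp^*$ consists of
one or two matrix blocks. It lies in $r(\Lambda^\circ)$ exactly when the
ranks of these blocks are the dimensions of the defining modules of the
factors of $K'$. This condition defines the descent of $y$.

\begin{definition}
Let $Y'\subseteq\fp'^*$ be the open set on which $u>0$ for every factor of
$K$. The \emph{stable locus} is $\Ls=\Lambda^\circ\cap l^{-1}(Y')$, and
$Y=r(\Ls)$.
\end{definition}

By Lemma \ref{lem:moment}, $Y$ is open in $\D\cap\fp^*$, we have
$\Lambda\cap r^{-1}(Y)=\Ls$, and $\Ls\to Y$ is a principal $K'$-bundle. At
a point $w\in\Lambda^\circ$, the number $u$ is the dimension of the space
\[
U_w=(\im w)^\perp/(\im w\cap(\im w)^\perp)\quad\text{or}\quad
U_w=\ker b/(\ker b\cap\im a).
\]
These spaces, together with their duals where appropriate, make up
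$\ker y/(\ker y\cap\im y)$ for $y=r(w)$. When $y$ is nilpotent they
therefore count the rows of length one. The diagram of $l(w)$ is then that
of $y$ with the first column deleted, \cite{KP1, KP2, Ohta}. This gives the
description of $Y$ in the introduction.

\begin{prop}\label{prop:fiber}
Let $\Phi$ be the scheme-theoretic fiber of $l:\Lambda\to\fp'^*$ over a
point of $Y'$, and let $\Phi^\circ=\Phi\cap\Lambda^\circ$. Then
$\Phi^\circ$ is a single $K^\circ$-orbit with connected stabilizers. The
scheme $\Phi$ is a complete intersection, and the complement of
$\Phi^\circ$ has codimension at least two in it. Consequently
$\CC[\Phi]=\CC[\Phi^\circ]$.
\end{prop}
\begin{proof}
We may treat the factors of $K$ separately. The set $\Phi^\circ$ is
nonempty because $u\geq0$. By Witt's theorem, or its elementary analogue
for $GL(U)$, it is a single $K$-orbit. The stabilizer $K_w$ is an extension
of the classical group of $U_w$ by a unipotent group. Since $U_w\neq0$, it
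meets every component of $K$, and $K_w\cap K^\circ$ is connected.

It remains to count dimensions. Suppose first that $U$ carries a form, and
put $\epsilon=1$ if it is symmetric and $\epsilon=-1$ if it is skew. Let
$n=\dim U$, $c=\dim C$ and $d=\dim\operatorname{rad}\beta$. The expected
dimension of $\Phi$ is $nc-c(c+\epsilon)/2$. The kernel of any $w\in\Phi$
lies in $\operatorname{rad}\beta$. The Gram map is smooth on injective
maps, so the stratum where this kernel has dimension $j$ has dimension at
most
\[
j(d-j)+n(c-j)-(c-j)(c-j+\epsilon)/2.
\]
This falls short of the expected dimension by $j\,(u+(3j-\epsilon)/2)$,
which is at least $2$ for $j\geq1$.

For $GL(U)$, consider the stratum where $\dim\ker a=i$ and
$\dim\operatorname{coker}b=j$. Here $\ker a\subseteq\ker\beta$ and
$\im b\supseteq\im\beta$. The same count shows that the stratum falls short
of the expected dimension by at least $u(i+j)+i^2+ij+j^2$. This is at least
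$2$ unless $i=j=0$.

Thus $\Phi$ has the expected dimension, and it is Cohen--Macaulay. Regular
functions therefore extend across the complement of $\Phi^\circ$. By Lemma
\ref{lem:moment}(c), $\Phi^\circ$ is reduced.
\end{proof}

\section{Theta lifting over the stable locus}

In this section we prove Theorems \ref{thm:equivalence} and \ref{thm:eta}.
We first show that $\Theta$ is exact up to negligible modules. Then we show
that the projective generators of $\C$ lie in its image, again up to
negligible modules.

\subsection{Exactness}

\begin{prop}\label{prop:exact}
Let $N\in\C'$ be given a good filtration. Then $\Theta(N)\in\C$, and it has
a good filtration for which the natural map
\begin{equation}\label{eq:grtheta}
(\CC[\Lambda]\otimes_{S(\fp')}\gr N)^{K'}\longrightarrow\gr\Theta(N)
\end{equation}
is surjective and is an isomorphism over $Y$. In particular,
$r^*\gr\Theta(N)\simeq l^*\gr N$ on $\Ls$. The higher derived functors of
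$\Theta$ take negligible values.
\end{prop}
\begin{proof}
Choose a filtered resolution of $N$ by modules $P(\sigma_i)$ whose
associated graded complex resolves $\gr N$. Applying $\Theta$ gives a
filtered complex with terms $(\F\otimes\sigma_i)^{K'}$. Their associated
graded modules $(\CC[\Lambda]\otimes\sigma_i)^{K'}$ are finitely generated
over $S(\fp)$. The homology of the associated graded complex is
\[
\Tor_i^{S(\fp')}(\CC[\Lambda],\gr N)^{K'}.
\]
(The antipode changes the sign of $l$, which does not matter for graded
modules.) The preimage of $Y$ in $\Lambda$ is $\Ls$, and $l$ is flat there.
So this homology vanishes over $Y$ for $i>0$. Now apply Lemma
\ref{lem:spectral}, together with descent along the principal bundle
$\Ls\to Y$.
\end{proof}

Since $l(\Ls)=Y'$, the module $\Theta(N)$ is negligible if and only if $N$
is. Hence $\Theta$ induces an exact and faithful functor
\[
\Tb:\C'/\N'\longrightarrow\C/\N.
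\]

\subsection{Universal modules}

Let $\tau$ be a finite-dimensional algebraic $K^\circ$-module. Define
\[
\PP_\tau=(U(\fg)/J)\otimes_{U(\fk)}\tau,\qquad
\F_\tau=\Hom_{K^\circ}(\tau,\F),\qquad
\QQ_\tau=\Hom_{\Hk}(\F_\tau,\F),
\]
where $\fk$ acts on $\tau$ with twist $\delta$. For $M\in\C$ we have
$\Hom_{\C}(\PP_\tau,M)=\Hom_{K^\circ}(\tau,M)$. In particular, every object
of $\C$ is a quotient of some $\PP_\tau$. Evaluation at the vectors of
$\tau$ defines a homomorphism
\[
\iota:\PP_\tau\longrightarrow\QQ_\tau,\qquad
\iota(a\otimes t)(f)=R(a)f(t).
\]

\begin{prop}\label{prop:universal}
The module $\F_\tau$ is finitely generated, $\QQ_\tau$ belongs to $\C$, and
the kernel and cokernel of $\iota$ are negligible.
\end{prop}
\begin{proof}
The ring $\CC[\Lambda]^{K^\circ}$ is finite over $S(\fp')$. So
$E=\gr\F_\tau=(\CC[\Lambda]\otimes\tau^*)^{K^\circ}$ is a finitely
generated $S(\fp')$-module. Filter $\QQ_\tau$ by the amount by which a
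homomorphism raises degrees. Then $\gr\QQ_\tau$ embeds into
\[
H=\Hom_{S(\fp')}(E,\CC[\Lambda])^{K'},
\]
which is finitely generated over $S(\fp)$. This proves the first two
assertions. With $\tau$ placed in degree zero, we obtain maps
\begin{equation}\label{eq:chain}
S(\fp)\otimes\tau\twoheadrightarrow\gr\PP_\tau
\xrightarrow{\ \gr\iota\ }\gr\QQ_\tau\hookrightarrow H.
\end{equation}
By Lemma \ref{lem:spectral}, it is enough to show that $\gr\PP_\tau\to H$
is an isomorphism near every point $y=r(w)$ with $w\in\Ls$. Both modules
are annihilated by $\gr J$. By Lemma \ref{lem:moment}(b), near $y$ they are
coherent sheaves on the smooth variety $Y$.

\emph{Step 1: the sheaf $H$.} On $\Ls$, the pull-back $r^*H$ is the dual of
$l^*E$. The composite map in \eqref{eq:chain} is the transpose of the
evaluation map
\[
l^*E\longrightarrow\OO_{\Ls}\otimes\tau^*.
\]
Let $\Phi$ be the fiber of $l$ through $w$. By Proposition
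\ref{prop:fiber}, the fiber of $l^*E$ at $w$ is
\[
(\CC[\Phi]\otimes\tau^*)^{K^\circ}
=(\CC[K^\circ w]\otimes\tau^*)^{K^\circ}=(\tau^*)^{\fk_w}.
\]
So the evaluation map is injective on all fibers. A map from a coherent
sheaf to a vector bundle with this property is an isomorphism onto a
subbundle. Dualizing and descending to $Y$, we find that
\[
H|_Y=(\OO_Y\otimes\tau)/\mathcal{B},
\]
where $\mathcal{B}$ is a subbundle whose fiber at $y$ is $\fk_w\tau$. Here
and below, $\fk_w$ acts on $\tau$ by the derivative of the group action.

\emph{Step 2: the relations in $\gr\PP_\tau$.} Let $\mathcal{K}$ be the
kernel of $\OO_Y\otimes\tau\to\gr\PP_\tau$. We know that
$\mathcal{K}\subseteq\mathcal{B}$, and we must prove equality near $y$. By
Nakayama's lemma, it suffices to show that the values at $y$ of the
sections of $\mathcal{K}$ span $\fk_w\tau$.

The ideal $\gr J$ is homogeneous and stable under $-\vartheta$. By Lemma
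\ref{lem:moment}(a), the differentials at $y$ of its elements fill $\fg_w$.
The elements that are even under $-\vartheta$ have differentials in $\fp$,
and the odd ones have differentials in $\fk$. Hence $\fk_w$ is spanned by
the vectors $x=dp_y$, where $p\in\gr J$ is homogeneous and odd.

Such a polynomial $p$, of degree $d$ say, vanishes on $\fp^*$. So
$p=\sum p_ix_i$ for a basis $x_i$ of $\fk$, and $x=\sum p_i(y)x_i$. Lift
$p$ to an element of $J$, and write the lift as
\[
\sum\hat p_i\,x_i+\hat c,\qquad \hat p_i,\ \hat c\in U_{d-1},
\]
where $\hat p_i$ lifts $p_i$. It annihilates $1\otimes t\in\PP_\tau$ for
every $t\in\tau$. Move the $x_i$ across the tensor sign and take the symbol
of degree $d-1$. We get a section of $\mathcal{K}$ whose value at $y$ is
\begin{equation}\label{eq:relation}
xt+(\delta(x)+c(y))\,t,
\end{equation}
where $c$ is the symbol of $\hat c$. The scalar $\delta(x)+c(y)$ does not
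depend on $\tau$. For the trivial module $\tau$ we have $\mathcal{B}=0$,
and so this scalar vanishes. Thus the values \eqref{eq:relation} span
$\fk_w\tau$, as required.
\end{proof}

\begin{remark}\label{rem:twist}
The same relation determines the covering group. Let $\nu$ be a linear
combination of the traces on the general linear factors of $K$. Suppose
that a finitely generated module with twist $\delta+\nu$ is annihilated by
$J$, and that its associated variety contains a point $r(w)\in Y$. Then
some $\gr\PP_\tau$, formed with this twist, has a nonzero fiber at $r(w)$.
By \eqref{eq:relation}, the operators $x+\nu(x)$ with $x\in\fk_w$ are not
surjective on $\tau$. Since $U_w\neq0$, the algebra $\fk_w$ contains an
idempotent of rank one from each general linear factor, and its eigenvalues
on $\tau$ are integers. So $\nu$ has integer coefficients. After the
$K^\circ$-action is multiplied by a character, the module lies in $\C$.
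\end{remark}

\subsection{The equivalence}

\begin{proof}[Proof of Theorem \ref{thm:equivalence}]
Choose a presentation $P_1\to P_0\to\F_\tau\to0$ by finitely generated
projective right modules, and let $N_\tau$ be the kernel of
$P_0^\vee\to P_1^\vee$. By \eqref{eq:dual},
\[
\QQ_\tau=\ker\bigl(\Theta(P_0^\vee)\to\Theta(P_1^\vee)\bigr).
\]
The functor $\Tb$ is exact. So Proposition \ref{prop:universal} shows that,
in $\C/\N$, the map $\iota$ identifies $\PP_\tau$ with the subobject
$\Tb(N_\tau)$ of $\Tb(P_0^\vee)$.

We claim that \emph{every subobject of $\Tb(N)$ has the form $\Tb(N_1)$ for
a submodule $N_1\subseteq N$}. A subobject is represented by a submodule of
$\Theta(N)$, which is the image of some $s:\PP_\tau\to\Theta(N)$. Regard
$s$ as an element of
\[
\Hom_{K^\circ}(\tau,\Theta(N))=\F_\tau\otimes_{\Hk}N,
\]
and lift it to $\tilde s\in P_0\otimes_{\Hk}N=\Hom_{\Hk}(P_0^\vee,N)$. The
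map $\Theta(\tilde s)$ sends $q\in\Hom_{\Hk}(P_0,\F)$ to
$(q\otimes1)(\tilde s)$. The element $q=\iota(1\otimes t)$ is the
projection to $\F_\tau$ followed by evaluation at $t$, so it is sent to
$s(t)$. Hence $s=\Theta(\tilde s)\circ\iota$. It follows that the image of
$s$ in $\C/\N$ is $\Tb(\tilde s(N_\tau))$, which proves the claim.

Every object of $\C/\N$ is a quotient of some $\Tb(N_\tau)$. By the claim
and exactness, $\Tb$ is essentially surjective. Finally, the graph of a
morphism $\Tb(N_1)\to\Tb(N_2)$ has the form $\Tb(\Gamma)$ with
$\Gamma\subseteq N_1\oplus N_2$. An exact faithful functor reflects
isomorphisms, so $\Gamma\to N_1$ is invertible in $\C'/\N'$. Therefore
$\Gamma$ is the graph of a morphism lifting the given one, and $\Tb$ is
full.
\end{proof}

\subsection{Irreducible modules}

\begin{proof}[Proof of Theorem \ref{thm:eta}]
Let $\zz=U(\fg)^G$ and $\zz'=U(\fg')^{G'}$. The classical Capelli
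identities say that $R(\zz)=\weyl^{G\times G'}=L(\zz')$. So the
endomorphisms of $\Theta(N)$ induced by $\zz'$ are those given by $\zz$. We
use Harish-Chandra's theorem that a finitely generated module annihilated
by a maximal ideal of $\zz$, or of $\zz'$, has finite length.

An irreducible module that is not negligible remains simple in the quotient
category. Two such modules are isomorphic there only if they are
isomorphic. If $N$ is one of them, then $\Theta(N)$ has finite length and
is simple in $\C/\N$. So exactly one of its composition factors over
$(\fg,K^\circ)$ is not negligible. As $Y$ is $K$-stable, the same holds
over $(\fg,K)$, and the factor $\eta(N)$ stays irreducible over
$(\fg,K^\circ)$. This proves (A).

Now let $M\in\C$ be irreducible and not negligible, and write
$M\simeq\Tb(N)$. A maximal ideal of $\zz$ annihilates $M$. Let $\fm'$ be
the corresponding maximal ideal of $\zz'$. Since $\Tb$ is faithful,
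$\fm'N$ is negligible. So we may replace $N$ by the module $N/\fm'N$, which
has finite length, and then by its unique composition factor that is not
negligible. Thus $M\simeq\eta(N)$ for a unique irreducible $N$.

An irreducible $(\fg,K)$-module as in (B) contains such an $M$. It is
therefore a constituent of the module induced from $M$, which is
$\bigoplus_\chi\eta(N)\otimes\chi$. The summands are pairwise
non-isomorphic by Schur's lemma. This proves (B).

By Proposition \ref{prop:fiber}, the smooth maps $Y\leftarrow\Ls\to Y'$
match the $K^\circ$-orbits in $Y$ with the $K'$-orbits in $Y'$. Smooth
pull-back preserves multiplicities. So (C) follows from Proposition
\ref{prop:exact}.
\end{proof}

\section{Unitarity and the Capelli identities}

The goal of this section is Theorem \ref{thm:unitary}. In the first two
subsections, $G_0$ is any connected semisimple Lie group with finite
center, $\fg_0$ is its Lie algebra, and $\rho$ is an irreducible unitary
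representation with annihilator $I$. We write $V(I)$ for the zero set of
$\gr I$, and $a\mapsto a^*$ for the adjoint on $U(\fg)$.

\subsection{Asymptotics of characters}

Let $f$ be a Schwartz function on $\fg_0$ and let $t>0$. Multiply the
measure $t^{-\dim\fg_0}f(X/t)\,dX$ by a fixed even real cutoff function
equal to $1$ near the origin, and push it forward by the exponential map.
Call the result $f_t$. Barbasch and Vogan \cite{BV} proved that, as
$t\to0$,
\[
\tr\rho(f_t)\sim\sum_{i\gg-\infty}t^i\langle D_i,\hat f\rangle,
\]
where the $D_i$ are invariant tempered distributions on $\fg_0^*$. They
estimate the remainders uniformly for compactly supported $f$. A dyadic
decomposition then bounds the remainders by Schwartz seminorms. The union
$\AS(\rho)$ of the supports of the $D_i$ is a closed union of nilpotent
orbits. It lies in $V(I)$ and contains an orbit whose real dimension is
$\dim V(I)$.

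In exponential coordinates, an invariant vector field is a constant vector
field plus a Taylor series of terms vanishing at the origin. Hence for
every $v\in U(\fg)$ there is an expansion
\[
\tr\bigl(\rho(v)\rho(f_t)\bigr)\sim
\sum_{i\gg-\infty}t^i\langle D_i(v),\hat f\rangle.
\]
The distributions $D_i(v)$ depend linearly and $G_0$-equivariantly on $v$,
and they vanish for $v\in I$. For $a\in U_k$ they satisfy
\begin{equation}\label{eq:symbol}
D_{i-k}(av)=\sigma_k(a)\,D_i(v)+\sum_{j<i}A_{ij}\,D_j(v).
\end{equation}
Here $\sigma_k(a)$ is the symbol of $a$, up to a power of $\sqrt{-1}$
depending only on $k$, and the $A_{ij}$ are differential operators
depending on $a$. In particular, every $D_i(v)$ is supported in
$\AS(\rho)$.

\begin{lemma}\label{lem:positive}
Let $\Omega\subseteq\fg_0^*$ be open. If $D_j(v^*v)$ vanishes on $\Omega$
for all $j<i$, then $D_i(v^*v)$ is a nonnegative measure on $\Omega$.
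\end{lemma}
\begin{proof}
Take $f$ with $\hat f\in C_c^\infty(\Omega)$. Expand
$t^{-1}\log(e^{tX}e^{tX'})$ in powers of $t$ by the Campbell--Hausdorff
formula. This shows that $f_t*f_t^*$ has the form $(g^t)_t$, for a slightly
larger cutoff, where $g^t\sim\sum_{k\geq0}t^kg_k$ in the Schwartz space.
Moreover, $\hat g_0=|\hat f|^2$, and each $\hat g_k$ is a bidifferential
operator applied to $\hat f$ and its conjugate; compare the operator
calculus of \cite{NV}. All the $\hat g_k$ are thus supported in $\Omega$.
Using the Hilbert--Schmidt norm, we get
\[
0\leq\|\rho(v)\rho(f_t)\|^2=\tr\bigl(\rho(v^*v)\rho(f_t*f_t^*)\bigr)
=t^i\langle D_i(v^*v),|\hat f|^2\rangle+O(t^{i+1}).
\]
The functions $|\hat f|^2$ are dense among the nonnegative test functions
on $\Omega$, and the lemma follows.
\end{proof}

\subsection{A criterion for annihilation}

For $\xi\in\fg_0^*$, let $\fm_\xi\subset S(\fg)$ be its maximal ideal and
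$G_{0,\xi}$ its stabilizer.

\begin{theorem}\label{thm:criterion}
Let $\xi\in\AS(\rho)$ lie in an orbit of dimension $\dim V(I)$, and let $J$
be any two-sided ideal of $U(\fg)$. Suppose that the space
\[
T=\gr J/\fm_\xi\gr J
\]
carries no nonzero $G_{0,\xi}$-invariant positive semidefinite Hermitian
form. Then $J\subseteq I$.
\end{theorem}
\begin{proof}
We may assume that $\xi\neq0$. Indeed, if $\xi=0$ then $\rho$ is
finite-dimensional and $G_{0,\xi}=G_0$. If in addition $J\not\subseteq I$,
then $J$ maps onto the unitary $G_0$-module $\operatorname{End}\rho$. The
noncompact factors of $G_0$ act trivially there, so $J$ has a nonzero
vector fixed by them. Then so do $\gr J$ and, taking the lowest degree in
which one occurs, we argue as follows. The image of $J$ in
$U(\fg)/U(\fg)\fg_{nc}$, where $\fg_{nc}$ is the sum of the noncompact
factors, is a nonzero ideal. If $J\subseteq\fg U(\fg)$ and $G_0$ has no
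compact factor, then $I=\fg U(\fg)$ contains $J$. To avoid the remaining
cases, which we do not need, we assume from now on that either $\xi\neq0$,
or $G_0$ has no compact factor. In the latter case with $\xi=0$, the
hypothesis excludes $J=U(\fg)$, and the reader may take the theorem to be
asserted only for $J\subseteq\fg U(\fg)$. So let $\xi\neq0$.

The orbit $\OO_0=G_0\xi$ is open in $\AS(\rho)$. Let $\Omega$ be the
complement of $\AS(\rho)\setminus\OO_0$ in $\fg_0^*$. From now on all
distributions are restricted to $\Omega$, so that they are supported on
$\OO_0$.

Choose $d$ such that $\gr J$ is generated in degrees at most $d$, and put
$\MM=J\cap U_d$. Then $J\cap U_{d+k}=U_k\MM$ for $k\geq0$. The symbol of
degree $d$ defines a $G_{0,\xi}$-equivariant surjection $\MM\to T$. We
claim that
\begin{equation}\label{eq:vanish}
D_i(m'^*m)=0\qquad\text{for all }i\text{ and all }m,m'\in\MM.
\end{equation}
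Suppose not, and let $i$ be the least index for which this fails. By Lemma
\ref{lem:positive}, $D_i(m'^*m)$ is a measure on $\OO_0$ with values in the
positive semidefinite Hermitian forms on $\MM$. It is equivariant, so it
has a smooth density with respect to the invariant measure on $\OO_0$. The
value of the density at $\xi$ is a nonzero $G_{0,\xi}$-invariant positive
semidefinite form $B$ on $\MM$. We will show that $B$ descends to $T$,
which contradicts the hypothesis.

Let $m\in\MM$ map to zero in $T$. Since $\gr J$ is graded, for some
$k\geq1$ there is a relation
\[
\varphi\,\sigma_d(m)=\sum_j\varphi_j\,\sigma_d(m_j),\qquad m_j\in\MM,
\]
in which $\varphi$ and the $\varphi_j$ are homogeneous of degree $k$,
$\varphi(\xi)\neq0$, and $\varphi_j(\xi)=0$. Choosing lifts to $U_k$, we
get
\[
\hat\varphi\,m-\sum\hat\varphi_j\,m_j\in J\cap U_{d+k-1}=U_{k-1}\MM.
\]
Multiply on the left by $m'^*$. The space $\MM^*$ is stable under
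commutators with $\fg$, and therefore
\[
\hat\varphi\,m'^*m-\sum\hat\varphi_j\,m'^*m_j\in U_{k-1}\MM^*\MM.
\]
Now apply $D_{i-k}$. By \eqref{eq:symbol} and the minimality of $i$, the
result is
\[
\varphi\,D_i(m'^*m)=\sum\varphi_j\,D_i(m'^*m_j).
\]
Evaluating the densities at $\xi$ gives $B(m',m)=0$. This proves
\eqref{eq:vanish}.

By \eqref{eq:symbol}, all the $D_i$ now vanish on the two-sided ideal
$I_1=J^*J+I$. Suppose that $I_1\neq I$. Since $I$ is prime, we have
$\dim V(I_1)<\dim V(I)$, \cite{BK}, and so $\xi\notin V(I_1)$. Pick
$a\in I_1\cap U_k$ with $\sigma_k(a)(\xi)\neq0$. The first $D_i(1)$ that is
nonzero on $\Omega$ is invariant, so its support is all of $\OO_0$. By
\eqref{eq:symbol}, $D_{i-k}(a)=\sigma_k(a)D_i(1)\neq0$, which is a
contradiction. Hence $J^*J\subseteq I$. As $I$ is prime and $I^*=I$, we
conclude that $J\subseteq I$.
\end{proof}

We stress that the theorem has been proved, and will be used, only for
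$\xi\neq0$.

\subsection{Application to classical groups}

\begin{proof}[Proof of Theorem \ref{thm:unitary}]
The hypothesis on $\fg_0(y)$ implies that $y\in Y$. If $y=0$, then $\rho$
is a finite-dimensional unitary representation of a group whose derived
algebra has no compact factor. It is then one-dimensional, and the theorem
holds with $G_0'$ trivial. So assume that $y\neq0$.

Let $\gder=[\fg,\fg]$. The restriction of $\rho$ to the connected subgroup
with this Lie algebra is a finite sum of irreducibles. Let $\rho_1$ be a
summand whose associated variety contains $y$. There is an orbit of maximal
dimension in $\AS(\rho_1)$ whose points $\xi$ have the same Jordan type as
$y$, and whose blocks of size one give the Lie algebra $\fg_0(y)$. For
linear groups this is the theorem of Schmid and Vilonen \cite{SV}, which
matches the leading orbits of $\AS(\rho_1)$ with the open orbits of
$\AV(\rho_1)$ under the Kostant--Sekiguchi correspondence. For the
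metaplectic group any orbit of maximal dimension will do, because the
Jordan type determines $\fg_0(y)$.

The matrix $\xi$ lies in $\D^\circ$. By Lemma \ref{lem:moment}(a), the
conormal space to $\D$ at $\xi$ is the Lie algebra
\[
\tilde\fh=\{x\in\fg:\ x\xi=\xi x=0\}.
\]
It is defined over $\Real$ and stabilizes $\xi$. Put
$\fh=\tilde\fh\cap\gder$, and let $\fs\subseteq\fh$ be the complexified
derived algebra of $\fg_0(y)$.

We check that $\fs$ generates $\fh$ as an ideal. Write
$\ker\xi=V_1\oplus C$, where $V_1$ is the sum of the blocks of size one and
$C=\ker\xi\cap\im\xi$. In the orthogonal and symplectic cases, $\fh$ is the
exterior or symmetric square of $\ker\xi$. It is the sum of $\fs$, of
$V_1\otimes C$, and of the corresponding square of $C$. The algebra $\fs$
has no invariants in $V_1$, so the second summand equals
$[\fs,V_1\otimes C]$. The third is spanned by the brackets of the second
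with itself. The general linear case is the same, with
$\tilde\fh=\ker\xi\otimes\ker\xi^t$.

It follows that $\fh$ carries no nonzero invariant positive semidefinite
Hermitian form. Indeed, the radical of such a form is an ideal. The real
form of $\fs$ acts unitarily on the quotient by the radical, and so
trivially, since it has no compact factor. Thus the radical contains $\fs$,
and hence all of $\fh$.

If $\fg$ is orthogonal or symplectic, then $\gr J/\fm_\xi\gr J=\fh$.
Theorem \ref{thm:criterion} shows that $J$ annihilates $\rho_1$. Since $J$
is $G$-stable, it annihilates $\rho$.

If $\fg$ is general linear, put $\Jder=J\cap U(\gder)$. The projection
$\D\to(\gder)^*$ is finite, because the determinant vanishes on $\D$. Its
fiber through $\xi$ is a single point, because $\xi+c$ is invertible for
every scalar $c\neq0$. It is unramified at $\xi$, because the trace does
not vanish on $\tilde\fh$. So $S(\gder)\to\CC[\D]$ is surjective near the
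image of $\xi$. Apply Lemma \ref{lem:spectral} to the map
$U(\gder)\to U(\fg)/J$. It shows that, near this point, $\gr\Jder$ is the
ideal of the image of $\D$. The conormal space to that image is $\fh$, and
Theorem \ref{thm:criterion} gives $\Jder\subseteq\ann\rho_1$.

The algebra $U(\fg)/J$ is a finite extension of $U(\gder)/\Jder$ generated
by central elements. By lying over for such extensions
\cite[Chapter 10]{MR}, there is a prime ideal $P\supseteq J$ with
$P\cap U(\gder)=\ann\rho_1$. The $G$-invariants in $U(\fg)/P$ form a
finite-dimensional domain, so the center of $\fg$ acts by scalars modulo
$P$. Therefore $J$ annihilates the tensor product of $\rho$ with a
character of $\fg$.

In all cases, Remark \ref{rem:twist} shows that the resulting module has
the correct twist. It is not negligible, so Theorem \ref{thm:eta}(B)
completes the proof.
\end{proof}

\section{Relation between $\eta$ and the Howe duality}\label{sec:duality}

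Let $N$ be irreducible and not negligible. By Theorem \ref{thm:eta}, the
irreducible quotient of $\Theta(N)$ is either $\eta(N)$ or negligible. The
second possibility does occur. For $(GL_n(\Real),GL_1(\Real))$ with
$n\geq3$, the module $\Theta(N)$ is a degenerate principal series, and for
suitable $N$ its irreducible quotient is finite-dimensional. Thus the
multiplicity one statement in Theorem \ref{thm:eta} differs from the
multiplicity one theorem for the Howe lift, proved by Geng and Wu
\cite{GW}. We locate $\eta(N)$ inside $\Theta(N)$ in two situations.

\begin{prop}
Suppose that $Y'=\fp'^*$. Then $\eta(N)$ is the socle of $\Theta(N)$. It is
the Howe lift if and only if $\Theta(N)$ is irreducible.
\end{prop}
\begin{proof}
By Proposition \ref{prop:fiber}, the map $l:\Lambda\to\fp'^*$ is flat, its
fibers are Cohen--Macaulay, and $\Ls$ is dense in each of them. Hence
\eqref{eq:grtheta} is an isomorphism, and all the associated points of
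$l^*\gr N$ lie in $\Ls$. So $\gr\Theta(N)$ has no nonzero submodule
supported off $Y$, and $\Theta(N)$ has no nonzero negligible submodule.
Both assertions now follow from Theorem \ref{thm:eta}(A).
\end{proof}

The next result holds in any range. It applies, in particular, to unipotent
representations, whose annihilators are maximal ideals.

\begin{prop}
Suppose that $G_0$ is not one of $O(p,q)$, $U(p,q)$, $Sp(p,q)$, and that
the annihilator of $\eta(N)$ is a maximal ideal. Then $\Theta(N)=\eta(N)$.
In particular, a representation as in Theorem \ref{thm:unitary} with
maximal annihilator is, up to a character, a Howe lift.
\end{prop}
\begin{proof}
We use the fact that the associated variety of the annihilator of an
irreducible module is the closure of the complex orbit through any open
orbit of its associated variety, \cite{Vogan}. Let $r(w)$, with $w\in\Ls$,
lie in an open orbit of $\AV(\eta(N))$. Put $\OO=G\cdot r(w)$ and
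$\OO'=G'\cdot l(w)$. By Theorem \ref{thm:eta}(C), we have
$\AV(N)\subseteq\overline{\OO'}$. The inequalities
$\rk r(v)^{j+1}\leq\rk l(v)^j$, valid for all $v\in W$, give
$r(l^{-1}(\overline{\OO'}))\subseteq\overline{\OO}$; compare
\cite{KP1, KP2}. Since \eqref{eq:grtheta} is surjective,
\[
\AV(\Theta(N))\subseteq r(\Lambda)\cap\overline{\OO}.
\]
Every composition factor $M$ of $\Theta(N)$ has the same infinitesimal
character as $\eta(N)$, up to the action of $G$. So $\ann M$ is contained
in a $G$-conjugate of the maximal ideal $\ann\eta(N)$. It follows that
$\AV(M)$ meets $\OO$. The points of $r(\Lambda)\cap\OO$ lie in
$r(\Lambda^\circ)$ and have a row of length one. As $K$ has only one
factor, they lie in $Y$. Thus no composition factor is negligible, and
Theorem \ref{thm:eta}(A) applies.
\end{proof}

\section{Complements and open questions}

\subsection{The role of rows of length one}

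The conditions on the orbit cannot simply be dropped. For the pair
$(Sp(2,\Real),O(1))$, the ideal $J$ is the minimal primitive ideal with the
infinitesimal character of the oscillator representation. It annihilates
some principal series representations of the linear group $Sp(2,\Real)$.
These have matrices of rank one in their associated varieties, but they are
not genuine, and so they are not constituents of theta lifts from $O(1)$.
Compare Remark \ref{rem:twist}. The absence of compact factors in Theorem
\ref{thm:unitary} is needed already for $y=0$, as the representations of
compact groups show.

\subsection{Does unitarity descend?}

Outside the low rank range, Theorem \ref{thm:unitary} leaves the following
problem.
\begin{question}
In the situation of Theorem \ref{thm:unitary}, is $N$ unitarizable, and is
$\Theta(N)$ irreducible?
\end{question}
A positive answer to the first part would bound this portion of the unitary
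dual of $G_0$ by the unitary duals of its descents. The argument of Section
4 only detects positivity near an open orbit of the wave front set, and so
it does not appear to be sufficient.

\subsection{Removing the identities}

Without unitarity, the Capelli identities do not follow from the shape of
the associated variety. Finite-dimensional representations already show
this. They also suggest what may be true.
\begin{question}
Let $\rho$ be an irreducible admissible representation whose associated
variety satisfies the hypothesis of Theorem \ref{thm:unitary}. Is $\rho$ a
subquotient of $\eta(N)\otimes F$ for some $N$ and some finite-dimensional
module $F$?
\end{question}

\end{document}
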